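\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\inv}{\mathrm{Inv}}
\newcommand{\Path}{\mathrm{Path}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\jon}{J\'onsson}

\title{On reconfiguration and J\'onsson ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The solutions of a constraint satisfaction problem form a
graph, in which two solutions are adjacent if they differ in one
variable. Over the Boolean domain it is known when paths in this graph
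are short and when they can be found efficiently. We answer both
questions for the constraint languages that arise from an arbitrary
finite idempotent algebra.

If the algebra has a Taylor term, then every component has diameter
linear in the number of variables, and reachability is decidable in
polynomial time. Otherwise, one of its languages has exponential
diameters and a {\bf PSPACE}-complete reachability problem. The same
holds when $k$ variables may change at once. For the problem of
deciding whether the whole graph is connected we obtain a trichotomy.
The main tool is a bound on the distance from a tuple to a J\'onsson
ideal.
\end{abstract}

\section{Introduction}

The Constraint Satisfaction Problem (CSP) asks whether a system of
constraints over a finite domain has a solution. In its reconfiguration
version two solutions are given, and one asks whether the first can be
turned into the second by changing one variable at a time, with all
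constraints satisfied throughout. This is a reachability question in a
graph of exponential size. In general it is {\bf PSPACE}-complete, and
the shortest transformation may be exponentially long.

As with the CSP, one may fix a constraint language and ask how hard the
problem remains. Gopalan, Kolaitis, Maneva and Papadimitriou
\cite{gkmp} classified the Boolean languages; their work was continued
in \cite{mty} and was corrected and completed in \cite{schwerdtfeger}.
In particular, for Horn, dual Horn, bijunctive and affine constraints,
diameters are linear and reachability is in {\bf P}. Thus a Boolean
language whose CSP with constants is tractable also has a tractable
reconfiguration problem.

Over larger domains the known results concern particular families.
Reachability is in {\bf P} for 3-colourings \cite{chj} and for
homomorphisms to square-free graphs \cite{wrochna}, and is
{\bf PSPACE}-complete for 4-colourings \cite{bonsma-cereceda}. Kimura
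and Suzuki \cite{kimura-suzuki} treat integer linear systems, and Kimura
\cite{kimura} uses partial operations to carry some of the tractable
Boolean cases to larger domains. Dismantlable targets, which include the
connected reflexive graphs with a near unanimity polymorphism
\cite{llz}, have connected solution graphs
\cite{brightwell-winkler,bbdl}. By the theorem of Bulatov \cite{bulatov}
and Zhuk \cite{zhuk}, the CSP is tractable for every language with a
Taylor polymorphism. Such polymorphisms are known to force trivial
topology on posets and simplicial complexes \cite{larose-zadori,meyer},
but those results do not bound distances. As far as we know, it has been
open whether a Taylor polymorphism makes reconfiguration tractable, and
even whether it rules out exponential diameters.

In this paper we show that it does both. Theorem~\ref{main-diameter}
states that, over a domain $A$, two connected solutions are joined by a
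path on which each variable changes at most $2|A|-1$ times. This is
within one of the best possible bound. The theorem also gives a linear
bound for moves that change any number of variables.
Theorem~\ref{main-complexity} then determines, for every finite
idempotent algebra, the worst-case complexity of reachability and of
connectedness over its languages. When instances may contain
existentially quantified variables, this yields a dichotomy for
reachability over every finite language with constants
(Corollary~\ref{dichotomy}).

Our use of distances and ideals has a precedent in the paper of Kiss and Valeriote \cite{kv} on
congruence distributivity. They measure distance in a compatible graph
on an algebra, use \jon\ terms to show that large balls are ideals, and
conclude that a connected algebra without proper ideals has diameter at
most one. The Absorption Theorem of Barto and Kozik \cite{bk} later
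extended this conclusion to Taylor algebras. When solving a CSP one
passes to an ideal and discards the tuples outside it. In
reconfiguration the two given tuples cannot be discarded, so they have
to be moved into the ideal. The new step, Theorem~\ref{walk}, shows that
this can be done without any variable returning to a value that it has
left.

\section{Preliminaries}

This section fixes our terminology and states the published results that
we use. The $i$th entry of a tuple $a$ is written $a_i$, and $\proj_I$
denotes projection onto a set $I$ of coordinates. The relational product
of binary relations is written $S\circ T$.

\subsection{The reconfiguration problem}

A constraint language $\Gamma$ is a set of finitary relations on a
finite set $A$. A $\Gamma$-formula is a conjunction of constraints, each
of which applies a relation from $\Gamma$ to a tuple of variables. A
primitive positive formula (pp-formula) may also use equalities and
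existential quantifiers. A formula $\varphi$ with $n$ free variables
defines a relation $R_\varphi\subseteq A^n$. The problem
$\mathrm{CSP}(\Gamma)$ asks whether a given $\Gamma$-formula is
satisfiable.

\begin{df}
For $R\subseteq A^n$ and $k\ge 1$, let $G_k(R)$ be the graph on $R$ in
which two tuples are adjacent if they differ in at most $k$ coordinates.
\begin{enumerate}
\item $\Path_k(\Gamma)$ is the problem of deciding, for a
$\Gamma$-formula $\varphi$ and tuples $a,b$, whether $a$ and $b$ are
vertices of the same component of $G_k(R_\varphi)$.
\item $\exists\Path_k(\Gamma)$ is the same problem for pp-formulas over
$\Gamma$.
\item $\Conn_k(\Gamma)$ is the problem of deciding, for a
$\Gamma$-formula $\varphi$, whether $G_k(R_\varphi)$ has at most one
component.
\end{enumerate}
\end{df}

For finite $\Gamma$ these problems lie in {\bf PSPACE}, by Savitch's
theorem. Our lower bounds are derived from the Boolean case.

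\begin{thm}\label{boolean}
\leavevmode
\begin{enumerate}
\item {\rm(\cite{gkmp})} There is a finite language $\Delta$ on
$\{0,1\}$ such that $\Path_1(\Delta)$ and $\Conn_1(\Delta)$ are
{\bf PSPACE}-complete, and such that there are $\Delta$-formulas
$\varphi$ in $n$ variables for which $G_1(R_\varphi)$ has a component of
diameter $2^{\Omega(n)}$.
\item {\rm(\cite{mty})} There is a finite language $\Delta$ on
$\{0,1\}$, all of whose relations are closed under $\wedge$, such that
$\Conn_1(\Delta)$ is {\bf coNP}-complete.
\end{enumerate}
\end{thm}

\subsection{Algebras}

All algebras under discussion are finite and idempotent: every term
operation satisfies $t(x,\ldots,x)=x$. The variety generated by $\m A$
is denoted $\V(\m A)$, and $\HS(\m A)$ is the class of homomorphic
images of subalgebras of $\m A$. A \emph{polynomial} is obtained from a
term operation by fixing some of its arguments. A unary polynomial $p$
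of a subalgebra of $\m A^n$ acts coordinatewise, in the sense that
$x_i=y_i$ implies $p(x)_i=p(y)_i$.

We use the five types of Tame Congruence Theory \cite{hm}: unary,
affine, Boolean, lattice and semilattice. The algebra $\m A$ is
\emph{Taylor} if $\V(\m A)$ omits the unary type. This is equivalent to
having a Taylor term, and it passes to all finite members of $\V(\m A)$.

\begin{df}
A \emph{tolerance} of $\m B$ is a reflexive, symmetric subuniverse of
$\m B^2$. An \emph{admissible graph} on $\m B$ is the union of a
non-empty set of tolerances. A reflexive, symmetric relation on $B$ is
\emph{connected} if its transitive closure is $B^2$.
\end{df}

Tolerances are preserved by all polynomials, and so admissible graphs
are preserved by unary polynomials. The restriction of an admissible
graph to a subalgebra is admissible.

\begin{df}
A non-empty subuniverse $C$ of $\m B$ is \emph{absorbing} if there is a
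term operation $t$ whose value lies in $C$ whenever all but at most one
of its arguments do. We call $\m B$ \emph{absorption-free} if it has no
proper absorbing subuniverse.
\end{df}

Absorption is transitive \cite[Proposition 2.4]{bk}, so a minimal
absorbing subuniverse is absorption-free. The preimage of an absorbing
subuniverse under a surjective homomorphism is absorbing. Hence
homomorphic images of absorption-free algebras are absorption-free.

A relation $S\subseteq C\times D$ is \emph{linked} if the bipartite
graph with parts $C$ and $D$ and edge set $S$ is connected.

\begin{thm}[Absorption Theorem {\cite[Theorem 2.3]{bk}}]\label{absorption}
Let $\m A$ be Taylor and let $\m C,\m D$ be finite absorption-free
members of $\V(\m A)$. The only linked subdirect subuniverse of
$\m C\times\m D$ is $C\times D$.
\end{thm}

\subsection{Algebras and the CSP}

Let $\inv(\m A)$ be the set of subuniverses of finite powers of $\m A$.
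It contains equality and, by idempotence, the singleton unary relations.
It is closed under pp-definitions. Conversely, if the operations of
$\m A$ are the polymorphisms of $\Gamma$, then every member of
$\inv(\m A)$ is pp-definable from $\Gamma$; see \cite{bjk}.

If $R$ is a subuniverse of $\m A^n$, then agreement outside a given set
of coordinates is a congruence of $\m R$. It follows that $G_k(R)$, with
a loop at each vertex, is an admissible graph on $\m R$.

\begin{thm}[\cite{bulatov,zhuk}]\label{bz}
If $\m A$ is Taylor and $\Gamma\subseteq\inv(\m A)$ is finite, then
$\mathrm{CSP}(\Gamma)$ is in {\bf P}.
\end{thm}

The next statement combines \cite[Proposition 3.1]{valeriote} with the
description of idempotent strictly simple algebras in \cite{szendrei}.

\begin{thm}\label{two-element}
If $\V(\m A)$ admits the unary type, then $\HS(\m A)$ contains a
two-element algebra whose operations are all projections. If $\V(\m A)$
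omits the unary type and admits the semilattice type, then $\HS(\m A)$
contains an algebra term equivalent to $(\{0,1\},\wedge)$.
\end{thm}

\section{Distances in subpowers}

\subsection{J\'onsson ideals}

The ideals of \cite{kv} were defined for algebras with a short sequence
of \jon\ terms. We use a later, related notion that makes sense in
any algebra. It is known as directed \jon\ absorption; see
\cite{barto-kazda,kkmm}.

\begin{df}\label{ideal}
A non-empty subuniverse $C$ of $\m B$ is a \emph{\jon\ ideal} if $\m B$
has ternary term operations $d_1,\ldots,d_r$ such that
\begin{eqnarray*}
d_1(x,x,z) &=& x,\\
d_j(x,z,z) &=& d_{j+1}(x,x,z) \quad\mbox{for $1\le j<r$},\\
d_r(x,z,z) &=& z,
\end{eqnarray*}
and $d_j(x,y,z)\in C$ for all $j$, all $x,z\in C$ and all $y\in B$.
\end{df}

The following facts are standard.

\begin{prp}\label{basic}
Let $\rho$ be an admissible graph on $\m B$.
\begin{enumerate}
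\item Every absorbing subuniverse of $\m B$ is a \jon\ ideal.
\item Every component of $\rho$ is a subuniverse of $\m B$.
\item If $\rho$ is connected, then so is its restriction to any \jon\
ideal.
\end{enumerate}
\end{prp}

\begin{proof}
If an $r$-ary term operation $t$ witnesses absorption, take
$d_j(x,y,z)=t(x,\ldots,x,y,z,\ldots,z)$, with $r-j$ copies of $x$ and
$j-1$ copies of $z$. This proves (1).

The transitive closure of $\rho$ is an equivalence relation preserved by
unary polynomials, and hence a congruence. Its classes are subuniverses
by idempotence, which gives (2).

For (3), let $a$ and $b$ lie in the ideal $C$. As $y$ runs along a path
from $a$ to $b$, the element $d_j(a,y,b)$ runs inside $C$ along a path
from $d_j(a,a,b)$ to $d_j(a,b,b)$. By the identities, these $r$ paths
join up to a path from $a$ to $b$.
\end{proof}

\subsection{The reduction to an ideal}

The goal of this subsection is to reach an ideal quickly from an
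arbitrary tuple. No Taylor term is needed for this.

\begin{df}
A path in a graph on a subset of $A^n$ is \emph{direct} if consecutive
tuples are distinct and no coordinate returns to a value that it has
left.
\end{df}

Along a direct path each coordinate changes at most $|A|-1$ times. The
length of the path is therefore at most $(|A|-1)n$.

We shall move a tuple together with a shrinking retract that contains
it. Producing retractions by iterating polynomials is a basic device of
Tame Congruence Theory, and extracting a fold from a homotopy is
familiar from the study of dismantlable structures
\cite{llz,maroti-zadori,bbdl}. We use two kinds of retraction: folds,
which move every point of the current retract by at most one step, and
retractions that fix the current tuple but may move other points far.
Both kinds are required to map the ideal into itself.

\begin{lm}\label{step}
Let $\rho$ be a connected admissible graph on $\m B$ and let $C$ be a
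\jon\ ideal of $\m B$. Let $E$ be the set of unary polynomials $p$ of
$\m B$ with $p(C)\subseteq C$. Suppose that $e\in E$ satisfies $ee=e$,
that $U=e(B)$ has more than one element, and that $u\in U$. Then there
is $e'\in E$ with
\[
e'e'=e',\qquad e'(B)\subsetneq U,\qquad (u,e'(u))\in\rho .
\]
\end{lm}

\begin{proof}
Assume that there is no such $e'$. The set $E$ is closed under
composition. Choose $\omega\ge2$ such that $f^{2\omega}=f^\omega$ for
all maps $f:B\to B$. If $f(B)\subseteq U$, then there are two
possibilities. Either $f$ permutes $U$, and $f^\omega$ is the identity
on $U$, or else $f^\omega(B)\subsetneq U$.

For $p\in E$ write $\hat p=epe$, and call $p$ \emph{regular} if $\hat p$
permutes $U$. The identity map is regular. Since $|U|>1$, no constant
map is regular.

\medskip\noindent
{\bf Claim 1.} \emph{If $p,q\in E$, $p$ is regular and $q(u)=p(u)$, then
$q$ is regular.}

\smallskip
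Let $f=\hat p^{\,\omega-1}\hat q$. Then $f\in E$, $f(B)\subseteq U$ and
$f(u)=\hat p^{\,\omega}(u)=u$. If $f$ did not permute $U$, then
$e'=f^\omega$ would have the three required properties, because
$e'(u)=u$ and $\rho$ is reflexive. So $f$ permutes $U$, and therefore
$\hat q$ does too.

\medskip\noindent
{\bf Claim 2.} \emph{Let $g(x,y)$ be a binary polynomial such that the
map $g_y:x\mapsto g(x,y)$ belongs to $E$ for every $y\in B$. If one
$g_y$ is regular, then all of them are.}

\smallskip
Otherwise, as $\rho$ is connected, there is a pair $(y,y')\in\rho$ with
$g_y$ regular and $g_{y'}$ not regular. The operation
$h(x,z)=(\hat g_z)^\omega(x)$ is a binary polynomial of $\m B$. Put
$e'=(\hat g_{y'})^\omega$. Then $e'\in E$, $e'e'=e'$ and
$e'(B)\subsetneq U$. The unary polynomial $z\mapsto h(u,z)$ preserves
$\rho$, and so
\[
(u,e'(u))=(h(u,y),h(u,y'))\in\rho .
\]
This contradicts our assumption and proves the claim.

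\medskip
Now take $d_1,\ldots,d_r$ as in Definition~\ref{ideal} and fix $c\in C$.
Let $p_0$ be the identity map, and let $p_j(x)=d_j(x,c,c)$ for
$1\le j\le r$. These maps belong to $E$, and the identities give
$p_{j-1}(x)=d_j(x,x,c)$.

Suppose that $p_{j-1}$ is regular and consider $g(x,y)=d_j(x,y,c)$.
Since $C$ is a \jon\ ideal, $g_y\in E$ for every $y\in B$. We have
$g_u(u)=p_{j-1}(u)$, so $g_u$ is regular by Claim~1. Then $g_c=p_j$ is
regular by Claim~2. By induction $p_r$ is regular. But $p_r$ is the
constant map with value $c$, a contradiction.
\end{proof}

\begin{thm}\label{walk}
Let $\m B$ be a subalgebra of $\m A^n$, let $\rho$ be a connected
admissible graph on $\m B$, and let $C$ be a \jon\ ideal of $\m B$. Then
every $a\in B$ is joined to an element of $C$ by a direct path in
$\rho$.
\end{thm}

\begin{proof}
Start with the identity map $e^{(0)}$ and with $u^{(0)}=a$. Write
$U^{(s)}=e^{(s)}(B)$. As long as $|U^{(s)}|>1$, apply Lemma~\ref{step}
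to $e^{(s)}$ and $u^{(s)}$. Call the resulting polynomial $e^{(s+1)}$,
and put $u^{(s+1)}=e^{(s+1)}(u^{(s)})$.

The sets $U^{(s)}$ decrease strictly, so the process ends with
$U^{(\ell)}=\{u^{(\ell)}\}$ for some $\ell$. Since $e^{(\ell)}$ maps the
non-empty set $C$ into itself, $u^{(\ell)}\in C$. Consecutive tuples
$u^{(s)}$ are related by $\rho$.

Suppose that some $w\in U^{(s+1)}$ has $w_i=u^{(s)}_i$. The polynomial
$e^{(s+1)}$ fixes $w$ and acts coordinatewise, so
$u^{(s+1)}_i=u^{(s)}_i$. Thus, if coordinate $i$ changes at step $s+1$,
its old value does not occur in coordinate $i$ of any member of
$U^{(s+1)}$. All later tuples lie in $U^{(s+1)}$. After deleting
repetitions we therefore have a direct path.
\end{proof}

For congruence distributive varieties this already bounds the diameter.

\begin{cor}
Suppose that $\V(\m A)$ is congruence distributive, and let $\rho$ be an
admissible graph on a subalgebra of $\m A^n$. Then any two tuples in the
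same component of $\rho$ are joined by a direct path.
\end{cor}

\begin{proof}
By \cite{kkmm}, $\m A$ has terms that satisfy the identities of
Definition~\ref{ideal} together with $d_j(x,y,x)=x$. So every
one-element subset of a component is a \jon\ ideal of that component,
and Theorem~\ref{walk} applies.
\end{proof}

\subsection{Absorption-free algebras}

In a general Taylor algebra the minimal ideals need not be singletons,
and we must also bound distances inside them. The starting point is the
analogue of the result of \cite{kv} on algebras without proper ideals: a
connected tolerance of an absorption-free Taylor algebra $\m C$ is equal
to $C^2$. This follows from Theorem~\ref{absorption}, because such a
tolerance is subdirect and linked.

\begin{lm}\label{log}
A connected admissible graph $\rho$ on an absorption-free Taylor algebra
$\m C$ has diameter at most $2\log_2|C|$.
\end{lm}

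\begin{proof}
We may assume that $|C|>1$. For a congruence $\alpha$, let $\bar\alpha$
be the intersection of all maximal proper congruences that contain
$\alpha$. If there are none, put $\bar\alpha=C^2$.

We choose tolerances $T_1,T_2,\ldots$ contained in $\rho$, and write
$\alpha_s$ for the congruence generated by $T_1\cup\cdots\cup T_s$. Thus
$\alpha_0$ is equality. If $\alpha_s\ne C^2$, take a maximal proper
congruence $\mu\supseteq\alpha_s$. Since $\rho$ is connected, there is a
tolerance $T_{s+1}\subseteq\rho$ that is not contained in $\mu$.

Let $\beta=\bar\alpha_{s+1}$. Then $\beta\not\subseteq\mu$, so
$\beta\vee\mu=C^2$. This says that the image of $\m C$ in
$\m C/\beta\times\m C/\mu$ is linked. Both factors are absorption-free,
so the image is the full product by Theorem~\ref{absorption}. Since
$\bar\alpha_s\subseteq\beta\cap\mu$, we obtain
\[
|C/\bar\alpha_s|\;\ge\;|C/(\beta\cap\mu)|\;=\;|C/\beta|\cdot|C/\mu|
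\;\ge\;2\,|C/\bar\alpha_{s+1}| .
\]
Hence $\alpha_\ell=C^2$ for some $\ell\le\log_2|C|$.

The relation $T_1\circ\cdots\circ T_\ell\circ T_\ell\circ\cdots\circ T_1$
is a tolerance that contains every $T_s$. It is therefore connected, and
so it equals $C^2$. Any two elements are thus at distance at most
$2\ell$ in $\rho$.
\end{proof}

For moves that change a single coordinate we can say more.

\begin{lm}\label{box}
Let $\m A$ be Taylor and let $\m C$ be an absorption-free subalgebra of
$\m A^n$. If $G_1(C)$ is connected, then
$C=\prod_{i=1}^n\proj_{\{i\}}(C)$.
\end{lm}

\begin{proof}
For $1\le i<n$, regard $\proj_{\{1,\ldots,i+1\}}(C)$ as a subdirect
relation between $\proj_{\{1,\ldots,i\}}(C)$ and $\proj_{\{i+1\}}(C)$.
An edge of $G_1(C)$ changes at most one of these two projections, so the
relation is linked. Both factors are homomorphic images of $\m C$ and
hence are absorption-free. By Theorem~\ref{absorption} the relation is
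the full product. The lemma follows by induction on $i$.
\end{proof}

\subsection{Omitting the semilattice type}

In this subsection we find a local test for connectedness of the whole
solution graph. For congruence modular varieties the next lemma follows
from the results on intersections of tolerances in
\cite{czedli-horvath}. Related connectivity theorems for varieties that
omit the unary and semilattice types appear in \cite{maroti-zadori,gmz}.

\begin{lm}\label{meet}
If $\m B$ omits the unary and semilattice types, then any intersection
of connected tolerances of $\m B$ is connected.
\end{lm}

\begin{proof}
Let $T$ be such an intersection and suppose that it is not connected.
Then $T$ is contained in a maximal proper congruence $\theta$. Let $U$
be a minimal set for the prime quotient $\langle\theta,B^2\rangle$. By
\cite[Theorem 2.8]{hm}, $U=e(B)$ for a unary polynomial $e$ with $ee=e$,
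and $U^2\not\subseteq\theta$.

The upper congruence of the quotient is $B^2$, so $U$ consists of a
single trace and is its own body. If the quotient has Boolean or lattice
type, then $|U|=2$ by \cite[Lemma 4.17]{hm}. If it has affine type, then
by \cite[Lemma 4.20]{hm} there is a polynomial $d$ with
$d(x,y,y)=x=d(y,y,x)$ for all $x,y\in U$.

Let $S$ be any connected tolerance. Applying $e$ to paths shows that
$S\cap U^2$ is connected on $U$. If $|U|=2$, this gives
$U^2\subseteq S$. In the affine case, applying $d$ to pairs $(x,y)$,
$(y,y)$, $(y,z)$ of $S\cap U^2$ shows that $S\cap U^2$ is transitive,
and again $U^2\subseteq S$. Therefore $U^2\subseteq T\subseteq\theta$, a
contradiction.
\end{proof}

\begin{cor}\label{local}
Suppose that $\V(\m A)$ omits the unary and semilattice types. Let
$\varphi$ be a satisfiable $\inv(\m A)$-formula and let $R=R_\varphi$.
Then $G_1(R)$ is connected if and only if $G_1(\proj_I(R))$ is connected
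for the set $I$ of variables of each constraint of $\varphi$.
\end{cor}

\begin{proof}
Projections take paths to paths, possibly with repetitions, so the
condition is necessary.

For the converse, call $z$ a \emph{mixture} of $x$ and $y$ if
$z_i\in\{x_i,y_i\}$ for all $i$. For the set $I$ of variables of a
constraint, let $T_I$ consist of the pairs $(x,y)\in R^2$ such that
every mixture of $\proj_I(x)$ and $\proj_I(y)$ lies in $\proj_I(R)$.
This relation is reflexive and symmetric. It is a subuniverse, because
operations commute with mixing along a fixed set of coordinates. It
contains all pairs whose projections onto $I$ differ in at most one
coordinate, and so it is connected by hypothesis.

By Lemma~\ref{meet} the intersection of the $T_I$ is connected. If
$(x,y)$ belongs to this intersection, then every mixture of $x$ and $y$
satisfies all constraints of $\varphi$. Hence $x$ and $y$ are joined in
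$G_1(R)$.
\end{proof}

\section{Proof of the main result}

We now combine the two reductions of the preceding section. The main
result has a combinatorial part and a computational part.

\begin{thm}\label{main-diameter}
Let $\m A$ be a finite idempotent Taylor algebra and let $\m R$ be a
subalgebra of $\m A^n$.
\begin{enumerate}
\item Every component of every admissible graph on $\m R$ has diameter
at most $4(|A|-1)n$. In particular, this holds for $G_k(R)$, for all
$k$.
\item Any two tuples in the same component of $G_1(R)$ are joined by a
path on which each coordinate changes at most $2|A|-1$ times.
\end{enumerate}
\end{thm}

\begin{thm}\label{main-complexity}
Let $\m A$ be a finite idempotent algebra and let $k\ge1$.
\begin{enumerate}
\item If $\V(\m A)$ omits the unary type, then for every finite
$\Gamma\subseteq\inv(\m A)$ the problems $\Path_k(\Gamma)$ and
$\exists\Path_k(\Gamma)$ are in {\bf P}, and a path can be found in
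polynomial time when one exists. Moreover, $\Conn_k(\Gamma)$ is in
{\bf coNP}.
\item If $\V(\m A)$ omits the unary and semilattice types, then
$\Conn_1(\Gamma)$ is in {\bf P} for every finite
$\Gamma\subseteq\inv(\m A)$.
\item If $\V(\m A)$ omits the unary type and admits the semilattice
type, then $\Conn_k(\Gamma)$ is {\bf coNP}-complete for some finite
$\Gamma\subseteq\inv(\m A)$.
\item If $\V(\m A)$ admits the unary type, then there is a finite
$\Gamma\subseteq\inv(\m A)$ for which $\Path_k(\Gamma)$ and
$\Conn_k(\Gamma)$ are {\bf PSPACE}-complete. For this $\Gamma$, the
components of $G_k(R_\varphi)$ can have diameter exponential in the
number of variables.
\end{enumerate}
\end{thm}

\begin{cor}\label{dichotomy}
Let $\Gamma$ be a finite language that contains all singleton unary
relations, and let $k\ge1$. If $\Gamma$ has a Taylor polymorphism, then
$\exists\Path_k(\Gamma)$ is in {\bf P}. Otherwise it is
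{\bf PSPACE}-complete.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{main-diameter}]
Let $a$ and $b$ lie in a component $K$ of an admissible graph $\rho$. By
Proposition~\ref{basic}, $K$ is a subuniverse. Let $C$ be a minimal
absorbing subuniverse of $\m K$. Then $\m C$ is absorption-free. By the
same proposition, $C$ is a \jon\ ideal of $\m K$ and $\rho$ is connected
on $C$.

Theorem~\ref{walk} gives direct paths from $a$ to some $a'\in C$ and
from $b$ to some $b'\in C$. Each has length at most $(|A|-1)n$. By
Lemma~\ref{log}, the distance from $a'$ to $b'$ is at most
\[
2\log_2|C|\;\le\;2n\log_2|A|\;\le\;2(|A|-1)n .
\]
This proves (1).

If $\rho$ is $G_1(R)$, then $C$ is the product of its projections by
Lemma~\ref{box}. We can then go from $a'$ to $b'$ inside $C$ by changing
each coordinate at most once. Each of the two direct paths changes a
coordinate at most $|A|-1$ times, and (2) follows.
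\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-complexity}]
(1) Let $\varphi$ be a pp-formula over $\Gamma$ with $n$ free variables,
and let $a,b\in A^n$. List the subsets of $\{1,\ldots,n\}$ of size
$\min(k,n)$ as $I_0,\ldots,I_{m-1}$, and put $L=4(|A|-1)nm$. Take
$n$-tuples of variables $x^{(0)},\ldots,x^{(L)}$, and let $\psi$ be the
conjunction of the following:
\begin{itemize}
\item $\varphi(x^{(s)})$ for $0\le s\le L$, with the quantified
variables of each copy replaced by new variables;
\item $x^{(0)}=a$ and $x^{(L)}=b$;
\item $x^{(s+1)}_i=x^{(s)}_i$ for $0\le s<L$ and
$i\notin I_{s\bmod m}$.
\end{itemize}

A solution of $\psi$ gives a walk from $a$ to $b$ in $G_k(R_\varphi)$.
Conversely, suppose that $a$ and $b$ lie in the same component. Since
$R_\varphi\in\inv(\m A)$, Theorem~\ref{main-diameter} joins them by a
path of length at most $4(|A|-1)n$. Assign a block of $m$ consecutive
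steps to each edge of this path. Traverse the edge at a step whose set
$I_j$ contains the coordinates that change, and stand still at all other
steps. This gives a solution of $\psi$.

The formula $\psi$ has polynomial size. It uses only $\Gamma$, equality
and singletons, which together form a finite subset of $\inv(\m A)$. By
Theorem~\ref{bz} its satisfiability can be decided in polynomial time. A
solution can be found by fixing the variables one at a time. Finally,
two solutions in different components are a certificate that
$G_k(R_\varphi)$ is disconnected, and we have just shown how to check
such a certificate.

\smallskip
(2) First test whether $\varphi$ is satisfiable, and accept if it is
not. The set $I$ of variables of a constraint has bounded size. So
$\proj_I(R_\varphi)$ can be computed by a bounded number of applications
of Theorem~\ref{bz}, using singleton constraints. Now apply
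Corollary~\ref{local}.

\smallskip
(3) and (4). By Theorem~\ref{two-element} there are a subalgebra $\m B$
of $\m A$ and a homomorphism $h$ from $\m B$ onto an algebra on
$\{0,1\}$. This algebra is term equivalent to $(\{0,1\},\wedge)$ in case
(3), and has only projections in case (4). Let $\Delta$ be the
corresponding language from Theorem~\ref{boolean}, enlarged by equality
and by the non-empty unary relations. For an $r$-ary $Q\in\Delta$, the
relation
\[
h^{-1}(Q)=\{x\in B^r : (h(x_1),\ldots,h(x_r))\in Q\}
\]
belongs to $\inv(\m A)$. Let $\Gamma$ be the set of these relations.

Given a $\Delta$-formula $\varphi$ in $n$ variables, form a
$\Gamma$-formula $\varphi'$ in $kn$ variables as follows. Replace each
variable by a block of $k$ variables, constrained to lie in $B$ and to
have the same image under $h$. Replace each constraint with relation $Q$
by the constraint $h^{-1}(Q)$ on the first variables of the relevant
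blocks.

Applying $h$ to the blocks maps $R_{\varphi'}$ onto $R_\varphi$. Each
fibre of this map is a product of subsets of $B$, and so is connected.
To change the image of a block one must change all $k$ of its variables.
Hence an edge of $G_k(R_{\varphi'})$ maps to an edge or a vertex of
$G_1(R_\varphi)$. Conversely, every edge of $G_1(R_\varphi)$ is the
image of an edge. The components of the two graphs therefore correspond
bijectively, and the map does not increase distances. The lower bounds
now follow from Theorem~\ref{boolean}. Membership in {\bf coNP} in case
(3) was proved in (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dichotomy}]
Let $\m A$ be the algebra of all polymorphisms of $\Gamma$. It is
idempotent. If it is Taylor, apply Theorem~\ref{main-complexity}(1).
Otherwise, the language provided by Theorem~\ref{main-complexity}(4) is
pp-definable from $\Gamma$. Substituting the definitions into a formula
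does not change the relation that it defines, so
$\exists\Path_k(\Gamma)$ is {\bf PSPACE}-hard.
\end{proof}

The number $2|A|-1$ in Theorem~\ref{main-diameter}(2) cannot be lowered
below $2|A|-2$, for any size of $A$.

\begin{ex}
Let $\m A=(\{0,\ldots,d-1\},\min)$ with $d\ge2$. Let $m\ge2$ and
$\ell=(d-1)m$. Define $v^{(0)},\ldots,v^{(\ell)}\in A^m$ by starting
from the zero tuple and adding $1$ to the coordinates $1,\ldots,m$ in
cyclic order, one coordinate at each step. Put
\[
R=\{(0,0,v^{(s)}),\ (1,1,v^{(s)}) : 0\le s\le\ell\}\ \cup\
\{(1,0,v^{(0)})\}.
\]
The $v^{(s)}$ form a chain, so $R$ is a subuniverse of $\m A^{m+2}$.
Two of the $v^{(s)}$ differ in exactly one coordinate only if they are
consecutive. Hence $G_1(R)$ is a path from $(0,0,v^{(\ell)})$ through
$(1,0,v^{(0)})$ to $(1,1,v^{(\ell)})$. Each of the last $m$ coordinates
changes $2d-2$ times along it.
\end{ex}

\section{Conclusion}

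For finite idempotent algebras, the condition that governs the
tractability of the CSP also governs reconfiguration. A Taylor term
gives linear diameters and polynomial time reachability for all finite
languages of the algebra, and without one there is a language for which
diameters are exponential and reachability is {\bf PSPACE}-complete.
Theorem~\ref{main-diameter} also has a purely algebraic consequence. In
a subalgebra of $\m A^n$, with $\m A$ Taylor, the join of two
congruences is an alternating relational product with $O(n)$ factors.

Our results do not classify $\Path_1(\Gamma)$ for each individual
language when quantifiers are not allowed. That problem is not
determined by the polymorphisms of $\Gamma$, and it can be tractable
without a Taylor polymorphism, as it is for 3-colourings \cite{chj}.

The diameter bounds use only the Absorption Theorem, but our algorithm
calls on the full strength of Theorem~\ref{bz}.

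\medskip
{\noindent\bf Problem 1:} Find a polynomial time algorithm for
$\Path_1(\Gamma)$, for languages with a Taylor polymorphism, that does
not depend on the algorithms of Bulatov and Zhuk.

\medskip
The local test of Corollary~\ref{local} is specific to moves that change
one variable, and Theorem~\ref{main-complexity} leaves one case of
$\Conn_k$ undecided.

\medskip
{\noindent\bf Problem 2:} Let $k\ge2$ and suppose that $\V(\m A)$ omits
the unary and semilattice types. Is $\Conn_k(\Gamma)$ in {\bf P} for
every finite $\Gamma\subseteq\inv(\m A)$?

\end{document}
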